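\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Om}{\Omega}
\newcommand{\w}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ks}{\operatorname{ks}}

\begin{document}

\title[Extremal Hodge metrics]
{Extremal Hodge metrics and the positivity of \\
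higher direct images of $(n-1)$-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to Y$ be a smooth family of minimal $n$-folds of general type.
We prove that $R^1f_*(\Om^{n-1}_{X/Y}\ot K_{X/Y}^k)$ is semi-positive for
every $k\ge 1$, so that the theorem of Fujita and Kawamata has a counterpart
one step below the top of the Hodge filtration.
The metric is obtained by maximizing Hodge norms over the spectral covers of
a fiber in its canonical bundle.
It gives a positive answer to the semi-positivity problem of Viehweg and Zuo
when the Kodaira--Spencer classes have non-zero $(n-1)$-st power.
\end{abstract}

\maketitle

\section{Introduction}

The classical positivity theorems for direct images concern relative forms of
top degree. We establish here a theorem of this kind for forms of the next
degree. We write $K=K_{X/Y}$ for the relative canonical bundle.

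\begin{thm}\label{main}
Let $f:X\lra Y$ be a smooth projective morphism of complex manifolds, with
connected fibers of dimension $n\ge2$. Assume that $K$ is $f$-semi-ample and
$f$-big. Then for every $k\ge1$, the sheaf
$R^1f_*(\Om^{n-1}_{X/Y}\ot K^k)$ has a continuous semi-positive Finsler metric.
\end{thm}

The sheaf need not be locally free, and the statement has the following meaning.
The dual spaces
$$
H^1(X_y,\Om^{n-1}\ot K^k)^*=H^{n-1}(X_y,\Om^1\ot K^{-k})
$$
carry norms $\|\cdot\|$ such that, for every local holomorphic section $w$ of
$R^{n-1}f_*(\Om^1_{X/Y}\ot K^{-k})$, the function $\|w\|$ is continuous and
$\log\|w\|$ is plurisubharmonic (we allow $-\infty$).
The norms remain bounded near semi-stable fibers, which gives the algebraic
statement.

\begin{thm}\label{nef}
Let $f:X\lra Y$ be a morphism with connected fibers from a projective manifold
of dimension $n+1\ge3$ onto a smooth curve.
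Let $S\subset Y$ be a finite set such that $\Delta=f^*S$ is a reduced simple
normal crossing divisor, and such that the other fibers are smooth with nef and
big canonical bundle. Then for every $k\ge1$, the vector bundle
$$
R^1f_*\big(\Om^{n-1}_{X/Y}(\log\Delta)\ot K^k\big)/\text{\rm torsion}
$$
is nef.
\end{thm}

This is false for $k=0$, and ``nef'' cannot be replaced by ``ample'' for $k=1$,
even for non-isotrivial families (Remark \ref{sharp}).

Since $\Om^1\ot K^{-1}=\bigwedge^{n-1}T$, the case $k=1$ measures the
$(n-1)$-st cup power of a Kodaira--Spencer class $\ks(\nu)\in H^1(X_y,T)$.

\begin{thm}\label{VZ}
Let $Y$ be a projective manifold, $S$ a reduced normal crossing divisor, and
$f:X\lra U=Y\setminus S$ a smooth projective family of connected $n$-folds with
$K$ $f$-semi-ample. Assume either that $n=2$, or that $n\ge3$ and $K$ is $f$-big.
Let $U_0\subset U$ be a non-empty Zariski open set such that
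$\ks(\nu)^{n-1}\ne0$ for every non-zero $\nu\in T_{U_0}$.
Then $\Om^1_Y(\log S)$ is weakly positive over $U_0$.
In particular, $\Om^1_Y$ is nef if $U_0=Y$.
\end{thm}

Viehweg and Zuo asked whether $\Om^1_Y(\log S)$ is weakly positive, perhaps even
over $U$, when $U$ is \'etale over the moduli stack \cite[Problem 1.5]{VZ}.
The version for semi-ample canonical bundles is \cite[Conjecture 1.1]{JLSZ}.
Zuo \cite{Z} proved weak positivity under a local Torelli hypothesis, and
Campana and P\u{a}un \cite{CP} proved that the determinant is big.
For $n=2$ our hypothesis is just the injectivity of $\ks$, so that
Theorem \ref{VZ} answers the question for minimal surfaces of every Kodaira
dimension. For $n\ge3$ we do not settle it: nothing is proved about directions
with $\ks(\nu)^{n-1}=0$. See Remark \ref{limit}.

Let us indicate where the difficulty lies.
The curvature of the $L^2$ metric on $R^qf_*(\Om^{n-q}_{X/Y}\ot K^{-k})$ is known
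from the works of Siu \cite{Siu1}, Schumacher \cite{Sch}, To--Yeung \cite{TY},
Naumann \cite{Na} and Berndtsson--P\u{a}un--Wang \cite{BPW}.
It contains one term of the wrong sign, the square norm of the cup product with
the Kodaira--Spencer class. These formulas therefore give semi-negativity on the
{\it kernel} of that product \cite[Theorem 1.1]{BPW}, as does the method of
\cite{VZ}. For $q=n-1$ we remove the restriction to the kernel.

We consider all the covers of a fiber defined in its canonical bundle by an
equation $\lam^m+a_1\lam^{m-1}+\dots+a_m=0$.
Each of them gives a Hodge norm to $w$, and we take the largest one.
By varying $a$ we can move the tautological $n$-form of the cover in the
direction of {\it any} holomorphic $n$-form.
The second derivative test at a maximum thus bounds an operator defined on the
whole of $H^{n,0}$. A duality formula (Proposition \ref{dual}) shows that this
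operator controls the term of the wrong sign, with exactly the constant needed.

Several ingredients are borrowed.
The comparison with the Hodge bundles of a cover is due to Viehweg and Zuo
\cite{VZ}, who use a cyclic cover. Deng \cite{D} built negatively curved Finsler
metrics from it. Spectral covers come from the theory of the Hitchin fibration
\cite{BNR}. For curves, maximizing Hodge norms over double covers gives the
Teichm\"uller norm (compare \cite{Fo}), and the plurisubharmonicity of that norm
\cite{Kr} served as a model.
For forms of top degree, positivity goes back to Griffiths \cite{Gr},
Fujita \cite{Ft}, Kawamata \cite{Ka} and Viehweg \cite{Vi}.
Its metric form is due to Berndtsson \cite{B}, and to Mourougane and Takayama
\cite{MT} for higher direct images.
Further developments can be found in \cite{PT}, \cite{QZZ} and \cite{W}.

\section{Preliminaries}

\subsection{Hodge bundles}\label{hb}

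For a real function $u$ and a vector $\xi$ of type $(1,0)$, we denote the Levi
form by $\CL_\xi u=\sum u_{i\bar j}\,\xi_i\overline{\xi_j}$.

Let $g:Z\lra B$ be a smooth projective morphism of relative dimension $n$, with a
relatively ample line bundle. The fibers may be disconnected.
Let $P^q\subset R^qg_*\Om^{n-q}_{Z/B}$ be the primitive Hodge bundle.
Its Hodge norm $|\cdot|$ is the $L^2$ norm of harmonic representatives, for any
K\"ahler form in the polarization class.
In a direction $\xi$ of type $(1,0)$, the Gauss--Manin connection is
$D_\xi+\theta_\xi$. Here $D$ is the metric connection of $P^q$, and
$\theta_\xi:P^q\lra P^{q+1}$ is the Higgs field.
We put $I(x,x')=\int x\wedge x'$, and we use the following standard facts \cite{Gr}.

(H1) The pairing $I:P^q\times P^{n-q}\lra\BC$ is $D$-parallel, and identifies each
factor isometrically with the dual of the other. Moreover
$I(\theta_\xi x,x')=-I(x,\theta_\xi x')$.

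(H2) For holomorphic vector fields $\xi,\eta$, flatness gives
$$
D_\xi\theta_\eta-D_\eta\theta_\xi-\theta_{[\xi,\eta]}
=\theta_\eta D_\xi-\theta_\xi D_\eta .
$$

(H3) For a holomorphic section $x$ of $P^q$,
$$
\CL_\xi|x|^2=|D_\xi x|^2+|\theta_\xi^*x|^2-|\theta_\xi x|^2 .
$$

Let $\perp$ denote the component orthogonal to $x$.
Where $x\neq0$, (H3) implies
\begin{equation}\label{levi}
\CL_\xi\log|x|^2\ \ge\ \frac{|(D_\xi x)^\perp|^2-|\theta_\xi x|^2}{|x|^2},
\qquad\text{with equality if } q=0 .
\end{equation}

\subsection{Set up}\label{setup}

Until the end of \S\ref{proof}, $f:X\lra Y$ is a smooth projective morphism of
complex manifolds with connected fibers of dimension $n\ge2$, and $K$ is
$f$-semi-ample. We fix an $f$-ample line bundle $H$, an integer $k\ge1$, and an
integer $m>k$ such that $K^m$ is $f$-generated.

Locally over $Y$ the bundle $K$ has a semi-positive metric.
Hence for $j\ge1$ the sheaf $f_*K^j$ is locally free, with fibers
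$H^0(X_y,K^j)$ \cite[\S4.3]{MT}. We set
$$
F^q_l=R^qf_*(\Om^{n-q}_{X/Y}\ot K^{-l}).
$$
Let $\theta:F^q_l\lra\Om^1_Y\ot F^{q+1}_l$ be the connecting homomorphism of the
sequence
\begin{equation}\label{koszul}
0\to f^*\Om^1_Y\ot\Om^{p-1}_{X/Y}\to
\Om^p_X/(f^*\Om^2_Y\wedge\Om^{p-2}_X)\to\Om^p_{X/Y}\to0
\end{equation}
tensored by $K^{-l}$, where $p=n-q$.
We choose the signs so that for $l=0$ it is the Higgs field of \S\ref{hb}.
The restriction to $X_y$ of a section $w$ of $F^q_l$ is denoted by $w_y$.

\section{Generalities on spectral covers}

\subsection{The family of spectral covers}

Let $\varpi:V\lra Y$ be the total space of $\bigoplus_{j=1}^mf_*K^j$.
A point $a=(a_1,\dots,a_m)\in V_y$ defines a hypersurface
$$
Z_a=\{\lam^m+a_1\lam^{m-1}+\dots+a_m=0\}
$$
in the total space of $K_{X_y}$.
The projection $\pi:Z_a\lra X_y$ is finite and flat, with
$\pi_*\CO_{Z_a}=\bigoplus_{j=0}^{m-1}K^{-j}$.
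We regard $\lam$ as a section of $\pi^*K$, and write $\lam_1,\dots,\lam_m$ for the
roots over a point of $X_y$.
The group $\BC^*$ acts on $V$ by $c\cdot a=(ca_1,c^2a_2,\dots,c^ma_m)$, and
$\lam\mapsto c\lam$ identifies $Z_a$ with $Z_{c\cdot a}$.

Let $B\subset V$ be the set where $Z_a$ is smooth.
Its complement is a $\BC^*$-invariant analytic subset.
By Bertini's theorem $B_y$ contains $(0,\dots,0,a_m)$ for general $a_m$, so $B_y$
is dense in $V_y$ for every $y$.
We apply \S\ref{hb} to the family $g:Z\lra B$ of these covers, polarized by $\pi^*H$.
A tangent vector $\xi$ of $B$ is called {\it vertical} if $\varpi_*\xi=0$.

\subsection{Comparison maps}

Let $l\ge1$, and let $w$ be a local section of $F^q_l$.
At $a\in B_y$ we define $\rho_l(w)$ to be the primitive part of the class
$$
\lam^l\,\pi^*w_y\in H^q(Z_a,\Om^{n-q}).
$$

\begin{lem}\label{compare}
(1) $\rho_l(w)$ is a holomorphic section of $P^q$, and
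$\theta_\xi\rho_l(w)=\rho_l(\theta_{\varpi_*\xi}w)$.
In particular $\theta_\xi\rho_l(w)=0$ if $\xi$ is vertical.

(2) Let $\w\in c_1(H|_{X_y})$ be a K\"ahler form, and let $\widetilde w$ be a
Dolbeault representative of $w_y$. Then at every $a\in B_y$,
$$
|\rho_l(w)|^2\le\int_{X_y}\sum_i|\lam_i|_\w^{2l}\,|\widetilde w|_\w^2\,dV_\w .
$$
\end{lem}

\begin{proof}
(1) Pull-back by $\pi:Z\lra X$, followed by multiplication by $\lam^l$, maps the
sequence \eqref{koszul} tensored by $K^{-l}$ to the sequence \eqref{koszul} for $g$.
The induced maps of direct images are holomorphic and commute with the connecting
homomorphisms. The projection to the primitive part has the same two properties.

(2) As $\pi$ is finite, the class $\pi^*[\w]$ contains a K\"ahler form $\w'$ on
$Z_a$. Put $\w_\ep=(1-\ep)\pi^*\w+\ep\w'$ for $0<\ep<1$.
The harmonic and primitive projections for $\w_\ep$ are orthogonal, and
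$\w_\ep\ge(1-\ep)\pi^*\w$. Therefore
$$
|\rho_l(w)|^2\le\int_{Z_a}|\lam^l\pi^*\widetilde w|^2_{\w_\ep}dV_{\w_\ep}
\le(1-\ep)^{-n}\int_{Z_a}|\lam|_\w^{2l}\,\pi^*|\widetilde w|^2_\w\,dV_{\w_\ep}.
$$
Now let $\ep$ tend to $0$.
\end{proof}

\subsection{The tautological form}

The section $1$ of $F^0_1=\CO_Y$ gives the {\it tautological form}
$e=\rho_1(1)$, a section of $P^0$. Its square norm is
$$
N(a)=|e|^2=\int_{X_y}\sum_i|\lam_i|^2_\w\,dV_\w .
$$
The integral does not depend on $\w$, and it defines a continuous function on all
of $V$. This function is positive off the zero section and satisfies
$N(c\cdot a)=|c|^2N(a)$. Hence $\{N=1\}$ is proper over $Y$.

\begin{lem}\label{period}
Let $a\in B_y$, and let $\xi=(\dot a_1,\dots,\dot a_m)$ be a vertical vector at $a$.

(1) Where $\pi$ is \'etale, the holomorphic $n$-form $D_\xi e$ is the derivative
$\dot\lam$ of the root $\lam$ in the direction $\xi$.

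(2) The map $\xi\mapsto D_\xi e$ is an isomorphism of $V_y$ onto
$P^0_a=H^0(Z_a,K_{Z_a})$.
\end{lem}

\begin{proof}
(1) Over $B_y$, the forms $e$ are the restrictions of one holomorphic $n$-form
$\sigma$ on $g^{-1}(B_y)$, the pull-back of the tautological $n$-form on the total
space of $K_{X_y}$. The Gauss--Manin derivative of $e$ is represented by
$(\widetilde\xi\,\lrcorner\,d\sigma)|_{Z_a}$, where $\widetilde\xi$ is a lift of $\xi$.
Since $d\sigma$ has type $(n+1,0)$, this restriction is independent of the lift.
Using local holomorphic lifts, we see that it is holomorphic.
Where $\pi$ is \'etale we take the lift with $\pi_*\widetilde\xi=0$, and we obtain
$\dot\lam$.

(2) If $\dot\lam=0$, then $\sum_j\dot a_j\lam^{m-j}$ vanishes on $Z_a$.
Over a general point of $X_y$ this polynomial of degree less than $m$ has $m$
distinct roots, so $\xi=0$.
By duality $\pi_*K_{Z_a}=\bigoplus_{j=1}^mK^j$, so the two spaces have the same
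dimension.
\end{proof}

\section{The extremal Hodge metric}

\subsection{Definition and continuity}

\begin{dfn}\label{def}
For $w\in H^{n-1}(X_y,\Om^1\ot K^{-k})$ we put
$$
\|w\|=\sup_{a\in B_y}\frac{|\rho_k(w)|}{|e|^k}.
$$
\end{dfn}

The quotient is $\BC^*$-invariant, and it is bounded on $\{N=1\}\cap B_y$ by
Lemma \ref{compare}\,(2). Thus $\|\cdot\|$ is a semi-norm.
For given $k$ and $m$ it depends only on the polarized fiber, so it is compatible
with base change.

\begin{lem}\label{cont}
If $w$ is a local section of $F^{n-1}_k$, then $y\mapsto\|w_y\|$ is continuous.
\end{lem}

\begin{proof}
Put $Q=|\rho_k(w)|^2$. Since $B$ is open and $Q/N^k$ is continuous on it,
$\|w_y\|$ is lower semi-continuous.

Let $t$ be local coordinates on $Y$.
By Lemma \ref{compare}\,(2), the functions $Q$ and
$|\rho_k(\theta_{\partial/\partial t_i}w)|$ are bounded near every point of $V$.
By (H3) and Lemma \ref{compare}\,(1), near such a point $Q+C|t|^2$ is
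plurisubharmonic on $B$ for some constant $C$.
It extends plurisubharmonically across $V\setminus B$.
So $Q$ has an upper semi-continuous extension to $V$, which is plurisubharmonic on
each $V_y$. Since $V_y\setminus B_y$ has measure zero, the sub-mean value
inequality gives $Q(a)\le\limsup_{B_y\ni b\to a}Q(b)$ for $a\in V_y$. Hence
$$
\|w_y\|^2=\max\{Q(a);\ a\in V_y,\ N(a)=1\}.
$$
This is upper semi-continuous in $y$, because $\{N=1\}$ is proper over $Y$.
\end{proof}

\subsection{Non-degeneracy}

\begin{lem}\label{nondeg}
Let $w\in H^{n-1}(X_y,\Om^1\ot K^{-k})$ be non-zero.
Then $\|w\|>0$ in each of the following cases:

(1) $K_{X_y}$ is big;

(2) $n=2$ and $c_1(H)\cup w=0$ in $H^2(X_y,\Om^2\ot K^{-k})$.
\end{lem}

\begin{proof}
Take $a=(0,\dots,0,a_m)$ with $a_m$ general, and let $R$ be the smooth, possibly
empty, divisor of $a_m$. Then $Z_a$ is a cyclic cover.
By \cite[3.16]{EV}, the decomposition into eigensheaves is
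$$
\pi_*\Om^1_{Z_a}=\Om^1\oplus\bigoplus_{j=1}^{m-1}\Om^1(\log R)\ot K^{-j},
$$
and $\lam^k\pi^*w$ is the image of $w$ in $H^{n-1}(\Om^1(\log R)\ot K^{-k})$.
By the residue sequence, this image vanishes only if $w$ comes from
$H^{n-2}(R,K^{-k})$ by the Gysin map.

(1) The bundle $K|_R$ is nef and big, so $H^{n-2}(R,K^{-k})=0$ by the
Kawamata--Viehweg theorem. Hence $\lam^k\pi^*w\ne0$.
Its non-primitive part comes from the corresponding eigenspace of
$H^{n-2}(Z_a,\CO)$. This eigenspace is $H^{n-2}(X_y,K^{-k})=0$.
So $\rho_k(w)\ne0$.

(2) The class $\lam^k\pi^*w$ is primitive by hypothesis, and we must show that it is
non-zero. This is clear if $R$ is empty. By (1), there remains the case where $X_y$
has Kodaira dimension one.
Then $R$ is a union of smooth fibers of the elliptic fibration.
We give $K$ the smooth metric defined by $|K^m|$.
On a smooth fiber $E$, the bundle $K^k|_E$ has a holomorphic section $s_E$ of
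constant norm one.

Let $\psi$ be a Dolbeault representative of a class in $H^1(X_y,\Om^1\ot K^k)$, and
let $\w\in c_1(H)$ be a K\"ahler form. The formula
$$
s|_E=\Big(\int_E\psi/s_E\Big)\Big(\int_E\w\Big)^{-1}s_E
$$
defines a holomorphic section of $K^k$ over the union of the smooth fibers.
It is bounded by $\sup|\psi|$, so it extends to $X_y$.
The class of $\psi-s\w$ restricts to zero in $H^1(R,\Om^1_R\ot K^k)$.
The Gysin map is the transpose of this restriction.
So if $\lam^k\pi^*w=0$, then
$\int w\wedge\psi=\int w\wedge s\w=0$ for every $\psi$.
This contradicts Serre duality.
\end{proof}

\subsection{A duality formula}\label{formula}

Let $Y$ be a disc with coordinate $t$, and let $w$ be a section of $F^{n-1}_k$.
Besides $e$, we consider the holomorphic sections
$$
v=\rho_k(w),\qquad \alpha=\rho_1(\theta_{\partial/\partial t}1),\qquad
\beta=\rho_k(\theta_{\partial/\partial t}w)
$$
of $P^{n-1}$, $P^1$ and $P^n$.
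By Lemma \ref{compare}\,(1), every lift $A$ of $\partial/\partial t$ to $B$ satisfies
\begin{equation}\label{lift}
\theta_Ae=\alpha,\qquad\theta_Av=\beta .
\end{equation}
Fix $a\in B$. By Lemma \ref{period}\,(2), there is a unique lift $A$ at $a$ with
$D_Ae=0$. We call it the {\it normal lift}.
By the same lemma, there is a linear map
$$
T:P^0_a\lra P^{n-1}_a,\qquad T(D_\xi e)=D_\xi v\quad\text{for vertical }\xi .
$$
Along a $\BC^*$-orbit the family $g$ is trivial, and $e$ and $v$ are homogeneous of
degrees $1$ and $k$. Therefore
\begin{equation}\label{euler}
Te=kv .
\end{equation}

\begin{prop}\label{dual}
For every $x\in P^0_a$ one has $I(\alpha,Tx)=-k\,I(x,\beta)$.
Consequently $k|\beta|\le|T|\,|\alpha|$, where $|T|$ is the operator norm.
\end{prop}

\begin{proof}
Write $x=D_\xi e$. Extend $\xi$ to a vertical holomorphic vector field near $a$, and
extend the normal lift to a holomorphic lift $A$ of $\partial/\partial t$.
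By (H1) and \eqref{lift},
$$
I(\alpha,v)=-I(e,\beta).
$$
We differentiate both sides along $\xi$ at $a$.

The fields $\xi$ and $[\xi,A]$ are vertical, so $\theta_\xi e$ and
$\theta_{[\xi,A]}e$ vanish identically. Since $D_Ae=0$ at $a$, (H2) gives
$D_\xi\alpha=\theta_Ax$ there. Thus
$$
\xi I(\alpha,v)=I(\theta_Ax,v)+I(\alpha,Tx)=-I(x,\beta)+I(\alpha,Tx).
$$

Let $y=\varpi(a)$, and let $\gamma$ be a $K^{-k}$-valued $(0,n)$-form on $X_y$
representing $(\theta_{\partial/\partial t}w)_y$. On $B_y$ we have
$$
I(e,\beta)=\int_{X_y}\Big(\sum_i\lam_i^{k+1}\Big)\wedge\gamma .
$$
The power sum is a polynomial in $a_1,\dots,a_m$, so we may differentiate under the
integral. By Lemma \ref{period}\,(1),
$$
\xi I(e,\beta)=(k+1)\int_{X_y}\Big(\sum_i\lam_i^k\dot\lam_i\Big)\wedge\gamma
=(k+1)\,I(x,\beta).
$$
Comparing the two derivatives gives the formula.
The inequality follows from it, since $|\beta|=\sup_{|x|=1}|I(x,\beta)|$ by (H1).
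\end{proof}

\section{Almost extremal covers, and the proof of Theorem \ref{main}}\label{proof}

The supremum in Definition \ref{def} may be reached only at singular covers.
We therefore use a barrier, as in the Omori--Yau maximum principle.

\begin{prop}\label{psh}
In the situation of \S\ref{setup}, $\log\|w\|$ is plurisubharmonic for every local
section $w$ of $F^{n-1}_k$.
\end{prop}

\begin{proof}
By Lemma \ref{cont} and base change, we may assume that $Y$ is a disc.
We use the notation of \S\ref{formula}, and put $Q=|v|^2$.

Suppose that $\log\|w\|^2$ is not subharmonic.
Then there are a point, say $t=0$, a closed disc $\overline W$ centered there, and a
smooth function $\chi$ with $\chi_{t\bar t}\le-c<0$, such that
$\log\|w\|^2-\chi$ vanishes at $0$ and is negative elsewhere on $\overline W$.
We may shrink $W$. Over $\overline W$, the $\BC^*$-invariant function
$$
h=\log Q-k\log N-\chi
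$$
on $B$ has supremum $0$, and its supremum over $\partial W$ is negative.
By Lemma \ref{compare}\,(2), there is a constant $C$ with $|\alpha|^2\le CN$ over
$\overline W$. We fix a real number $p>1+C/c$.

\smallskip
(i) {\it Choice of a cover.}
Near the origin of $V_0$, choose a holomorphic function on $V$ which vanishes on
$V\setminus B$ but not identically on $V_0$.
Its homogeneous components for the $\BC^*$-action also vanish on $V\setminus B$.
After shrinking $W$, we thus find a holomorphic function $\delta$ on $V$ over a
neighborhood of $\overline W$, homogeneous of some degree $d\ge1$, with
$\{\delta\ne0\}\subset B$ and $\delta|_{V_0}\not\equiv0$.
We scale it so that $|\delta|^2\le N^d$ over $\overline W$. For $\ep>0$, consider
$$
G_\ep=\exp(ph)+\ep\log(|\delta|^2/N^d).
$$
This function is $\BC^*$-invariant, it is continuous on $\{\delta\ne0\}$, and on
$\{N=1\}$ it tends to $-\infty$ as $\delta\to0$.
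It therefore attains its maximum over $\overline W$ at a point $a_\ep\in B$ with
$N(a_\ep)=1$.

The supremum of $h$ on $\{\delta\ne0\}$ is still $0$, and $G_\ep\le\exp(ph)$.
Hence $h(a_\ep)\to0$ as $\ep\to0$.
For small $\ep$, the point $a=a_\ep$ lies over the open disc $W$, and $Q(a)>0$.
The Levi form of $G_\ep$ at $a$ is semi-negative, and $\log|\delta|^2$ is
pluriharmonic there. So every tangent vector $\xi$ at $a$ satisfies
\begin{equation}\label{max}
\CL_\xi h+p\,|\xi h|^2\le\eta\,\CL_\xi\log N,
\qquad\text{where }\eta=\frac{\ep d}{p\exp(ph(a))}.
\end{equation}
We take $\ep$ so small that $\eta\le1/p$.
Multiplying $w$ by a constant and adding a constant to $\chi$, without changing $h$,
we may assume that $|e|=|v|=1$ at $a$.

\smallskip
(ii) {\it The vertical directions.}
Let $x\in P^0_a$ be orthogonal to $e$, and write $x=D_\xi e$ with $\xi$ vertical.
Write $Tx=bv+u$ with $b\in\BC$ and $u\perp v$. Then $\xi h=b$.
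Since $\theta_\xi e=0$ and $\theta_\xi v=0$, \eqref{levi} gives
$\CL_\xi\log N=|x|^2$ and $\CL_\xi\log Q\ge|u|^2$.
Thus \eqref{max} yields
$$
|u|^2+p|b|^2\le(k+1/p)|x|^2 .
$$
By \eqref{euler}, for $z\in\BC$ we get
\begin{align*}
|T(ze+x)|^2=|kz+b|^2+|u|^2
&\le\frac{p}{p-1}k^2|z|^2+p|b|^2+|u|^2\\
&\le\frac{p}{p-1}k^2\big(|z|^2+|x|^2\big).
\end{align*}
Hence $|T|^2\le k^2p/(p-1)$, and Proposition \ref{dual} gives
\begin{equation}\label{key}
|\beta|^2\le\frac{p}{p-1}|\alpha|^2 .
\end{equation}

\smallskip
(iii) {\it The normal direction.}
Let $A$ be the normal lift at $a$. By \eqref{levi} and \eqref{lift},
$$
\CL_A\log N=-|\alpha|^2,\qquad\CL_A\log Q\ge-|\beta|^2 .
$$
The first equality and \eqref{max} show that $\CL_Ah\le0$.
On the other hand, by \eqref{key} and $k\ge1$,
$$
\CL_Ah\ \ge\ k|\alpha|^2-|\beta|^2+c\ \ge\ c-\frac{|\alpha|^2}{p-1}
\ \ge\ c-\frac{C}{p-1}\ >\ 0 .
$$
This is a contradiction.
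\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The semi-norms of Definition \ref{def} are norms by Lemma \ref{nondeg}\,(1).
Lemma \ref{cont} and Proposition \ref{psh} give the remaining assertions.
\end{proof}

\begin{rem}\label{limit}
Definition \ref{def} makes sense on every $F^q_k$.
We used $q=n-1$ to ensure that $\beta$ is dual to holomorphic $n$-forms.
The restriction cannot simply be dropped from Proposition \ref{psh}.
For Calabi--Yau threefolds and $q=k=1$ one obtains the Weil--Petersson metric,
whose curvature is positive at some points for the mirror quintic \cite{COGP}.
\end{rem}

\section{Singular fibers, and the proofs of Theorems \ref{nef} and \ref{VZ}}

\subsection{Boundedness of the metric}

Let $f:X\lra Y$ be a projective morphism from a manifold onto a polydisc, and let
$S=\{t_1=0\}$. Assume that $\Delta=f^{-1}(S)_{\rm red}$ has simple normal crossings,
and that
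$$
T_X(-\log\Delta)\lra f^*T_Y(-\log S)
$$
is surjective. Let $\CT$ be the kernel, and put $\CK=\det\CT^*$.
Assume that over $Y\setminus S$ we are in the situation of \S\ref{setup}, with $H$
the restriction of an $f$-ample line bundle on $X$. The sheaf
$$
\CW_k=R^{n-1}f_*\big(\textstyle\bigwedge^{n-1}\CT\ot\CK^{1-k}\big)
$$
extends $F^{n-1}_k$.

\begin{lem}\label{bounded}
Assume either that $k=1$, or that $\dim Y=1$ and $f^*S$ is reduced.
Then for every section $w$ of $\CW_k$, the function $\|w\|$ is bounded near the origin.
\end{lem}

\begin{proof}
We shrink $Y$ whenever necessary.
Let $\w_0\in c_1(H)$ be a K\"ahler form on $X$, and let $s_i$ define the components of
$\Delta$, with $|s_i|$ small. For small $\ep>0$,
$$
\w=\w_0-\ep\sum_i\sqrt{-1}\,\partial\bar\partial\log(-\log|s_i|^2)
$$
is a K\"ahler form of Poincar\'e type on $X\setminus\Delta$.
Its restriction to $X_y$, for $y\notin S$, lies in $c_1(H)$.
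Smooth forms on $X$ and smooth sections of $T_X(-\log\Delta)$ have bounded $\w$-norm.

Represent $w$ by a smooth $(0,n-1)$-form on $X$, and fix a smooth metric $|\cdot|_0$
on $\CK$. For $a\in B_y$, the product $\lam_i^{k-1}w$ is a form with values in
$\bigwedge^{n-1}T_{X_y}$, of $\w$-norm $O(|\lam_i|_0^{k-1})$.
Lemma \ref{compare}\,(2) gives
$$
|\rho_k(w)|^2\le C\,\big(\max_i\sup_{X_y}|\lam_i|_0\big)^{2k-2}N(a),
$$
with $C$ independent of $y$ and $a$. This settles the case $k=1$.

In the other case, $V$ extends to the vector bundle
$\overline V=\bigoplus_jf_*\CK^j$, whose fiber at $0$ injects into
$\bigoplus_jH^0(X_0,\CK^j)$.
Using the $\BC^*$-action, we may assume that $a$ lies in a fixed sphere bundle of
$\overline V$. Then the $|\lam_i|_0$ are bounded.
It remains to see that $N(a)$ is bounded away from zero.
Suppose that $a$ tends to a point $a^0\ne0$ over the origin.
Since $X_0$ is reduced, some $a^0_j$ does not vanish at a smooth point of $X_0$.
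Near that point $f$ is a submersion and $\CK=K$.
Integrating over a neighborhood of it, we get $\liminf N(a)>0$.
\end{proof}

\subsection{Nefness}

\begin{proof}[Proof of Theorem \ref{nef}]
By the base point free theorem, $K$ is $f$-semi-ample over $Y\setminus S$.
We take $H$ ample on $X$. Let $\CE$ be the vector bundle in the statement.
Since $f^*S$ is reduced, $\CK$ is the relative dualizing sheaf, and relative duality
gives $\CE^*=\CW_k/\text{torsion}$.

Let $\phi:C\lra Y$ be a finite morphism from a smooth projective curve, and let
$M\subset\phi^*\CE^*$ be a line subbundle.
A local generator of $M$ has the form $w=\sum c_i\phi^*w_i$, with holomorphic
functions $c_i$ and local sections $w_i$ of $\CW_k$.
Outside a finite subset of $C$, the function $\|w\|$ is well defined and positive,
and $\log\|w\|$ is subharmonic, by Theorem \ref{main}.
Near the remaining points $\|w\|$ is bounded, by Lemmas \ref{cont} and \ref{bounded}.
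So $\log\|w\|$ extends subharmonically.
Thus $M$ has a singular metric of semi-negative curvature, and $\deg M\le0$.
This means that $\CE$ is nef.
\end{proof}

\begin{rem}\label{sharp}
Let $\kappa:\mathcal C\lra Y$ be a non-isotrivial smooth family of curves over a
projective curve. Let $Z$ be a canonically polarized $(n-1)$-fold with
$H^0(Z,K_Z)\ne0$, and put $X=\mathcal C\times Z$.
Then $R^1f_*(\Om^{n-1}_{X/Y}\ot K^k)$ has the direct summand
$$
R^1\kappa_*K_{\mathcal C/Y}^k\ot H^0(Z,K_Z^{k+1}).
$$
This summand has negative degree for $k=0$, and is trivial for $k=1$.
\end{rem}

\subsection{The cotangent bundle of the base}

Recall that a vector bundle $\CF$ on $Y$ is {\it weakly positive over} $U_0$ if, for
one (equivalently, any) ample line bundle $\CH$ and every $i>0$, there is $j>0$ such
that $S^{ij}\CF\ot\CH^j$ is generated over $U_0$ by its global sections.

\begin{proof}[Proof of Theorem \ref{VZ}]
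(i) {\it The metric.}
Extend $f$ to a morphism of projective manifolds onto $Y$, still denoted by $f$, such
that the preimage of $S$ has simple normal crossings.
Take $H$ ample on the total space, and take $k=1$.
On the total space of $T_U$ we define
$$
\Phi(\nu)=\|\ks(\nu)^{n-1}\|^{1/(n-1)} .
$$
We have $\Phi(c\nu)=|c|\Phi(\nu)$.
Applying Lemma \ref{cont} and Proposition \ref{psh} to the pull-back of the family to
$T_U$, we see that $\Phi$ is continuous and $\log\Phi$ is plurisubharmonic.
By Lemma \ref{nondeg}, $\Phi(\nu)>0$ for non-zero $\nu\in T_{U_0}$.
For $n=2$ we use here that $c_1(H)\cup\ks(\nu)=0$, which holds because $H$ is defined
on the whole family.

By generic smoothness, the hypotheses of Lemma \ref{bounded} hold near every point of
$S$ outside a subset of codimension two in $Y$.
Near such a point $\ks$ extends to a map $T_Y(-\log S)\lra R^1f_*\CT$, and products of
$n-1$ of its values are sections of $\CW_1$.
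So $\Phi$ is locally bounded there on the total space of $T_Y(-\log S)$.
Hence $\log\Phi$ extends plurisubharmonically outside a subset of codimension two, and
then everywhere.

Put $\CF=\Om^1_Y(\log S)$. We have obtained a singular metric $h$ of semi-positive
curvature on $\CO(1)$ over $\BP(\CF)$, whose weights are locally bounded over $U_0$.

\smallskip
(ii) {\it Global sections.}
The rest is standard (compare \cite{PT}).
Choose $\CH$ very ample with $\CO(1)\ot\CH$ ample.
By Siu's uniform global generation theorem \cite[Proposition 1]{Siu2}, there is $b>0$
such that $\CO(l)\ot\CH^b\ot\mathcal I(h^{l-b})$ is globally generated for all $l\ge b$.
The multiplier ideal $\mathcal I(h^{l-b})$ is trivial over $U_0$.

Given $i$, take $l=i(b+1)$.
The space $\Gamma=H^0(Y,S^l\CF\ot\CH^b)$ has no base points on $\BP(\CF)$ over $U_0$.
So over $U_0$ the algebra $\bigoplus_rS^{rl}\CF\ot\CH^{rb}$ is a finite module over
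$\bigoplus_rS^r\Gamma\ot\CO_Y$. Hence there is $r_0$ such that
$$
S^r\Gamma\ot S^{r_0l}\CF\lra S^{(r+r_0)l}\CF\ot\CH^{rb}
$$
is surjective over $U_0$ for all $r\ge0$.
Choose $r$ so that $S^{r_0l}\CF\ot\CH^r$ is globally generated.
Then $S^{ij}\CF\ot\CH^j$ is generated over $U_0$ for $j=(r+r_0)(b+1)$.
\end{proof}

\end{document}
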